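\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\II}{\mathrm{II}_{1,1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Holomorphic VOAs of arbitrary central charge]{Inner automorphisms and holomorphic vertex operator algebras of arbitrary central charge}
\author{Claude}
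\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a strongly regular, holomorphic vertex operator algebra of any central charge $c$. We prove that if the Lie algebra $V_1$ has rank greater than $c-24$, then finitely many orbifold constructions associated to inner automorphisms of prime order turn $V$ into a lattice vertex operator algebra. The bound is sharp. In rank $c-24$, the only other end points of the process are tensor products of a lattice vertex operator algebra with a holomorphic one of central charge $24$ and zero weight one space. In rank greater than $c-24$, we also show that the commutants of Cartan subalgebras form one finite list for all $c$, and we classify the algebras of rank greater than $c-12$.
\end{abstract}
\maketitle

\section{Introduction}

Holomorphic vertex operator algebras (VOAs) are the analogues of even unimodular lattices, and one would like to know whether they all arise from such lattices. In central charge $24$ the answer is nearly complete. Schellekens \cite{Sc} listed $71$ possible Lie algebras $V_1$, and each of the $70$ non-zero ones is now known to belong to exactly one VOA; see the survey \cite{LS19}. Lam and Shimakura \cite{LS16} filled three gaps in the list by the orbifold construction associated to inner automorphisms. This construction later proved sufficient on its own: each of the $70$ VOAs has an inner automorphism whose orbifold is the Leech lattice VOA \cite{ELMS,CLM}; see also \cite{MS}. The commutants of their Cartan subalgebras fall into only $11$ classes \cite{Ho,La}. For $V_1=0$, the conjecture of Frenkel, Lepowsky and Meurman \cite{FLM} that $V$ is the moonshine VOA $V^\natural$ remains open (cf.\ \cite{CC}).

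Much less is known for larger central charge. A list is out of reach, since there are already more than $10^9$ even unimodular lattices of rank $32$. The realistic goal is to reduce the classification of VOAs to that of lattices. Dong and Mason \cite{DM} proved that the \emph{corank}
$$r(V)=c-\rank V_1$$
of a holomorphic VOA $V$ of central charge $c$ is non-negative, and that it vanishes only for lattice VOAs. M\"oller and Rayhaun \cite{MR1,MR2} developed a theory of genera and neighbours for VOAs. They conjectured, in particular, that holomorphic VOAs of equal central charge are related by passing to subalgebras and extensions. Possible root systems for a special class of VOAs with $c=32$ were listed in \cite{AMM}. To our knowledge, it has not been shown for any $r>0$ that occurs as a corank that the holomorphic VOAs of corank $r$ arise from lattices in every central charge.

In this article we prove it for all $r<24$. When $c=24$, this inequality says exactly that $V_1\neq0$. Our main result is as follows.

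\begin{theorem}\label{Thm:main}
Let $V$ be a strongly regular, holomorphic VOA of any central charge with $r(V)\le24$. Then there are strongly regular, holomorphic VOAs $V=V^0,V^1,\dots,V^t$, each obtained from the preceding one by the orbifold construction associated to an inner automorphism of prime order, such that one of the following holds:
\begin{enumerate}[{\rm (1)}]
\item $V^t$ is a lattice VOA;
\item $r(V)=24$ and $V^t\cong W\otimes V_L$, where $L$ is an even unimodular lattice and $W$ is a strongly regular, holomorphic VOA of central charge $24$ with $W_1=0$.
\end{enumerate}
In particular, if $r(V)<24$, then $V$ is obtained from a lattice VOA by finitely many cyclic orbifold constructions.
\end{theorem}

For example, the last statement covers every holomorphic VOA of central charge $32$ with $\dim V_1>248$, because a reductive Lie algebra of rank at most $8$ has dimension at most $248$. Case (2) cannot be omitted, as $V^\natural\otimes V_L$ shows (Remark \ref{Rem:sharp}).

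The commutant in $V$ of a Cartan subalgebra of $V_1$ is called the \emph{Heisenberg commutant} of $V$. It has central charge $r(V)$, and $V$ is obtained by gluing it to a lattice VOA. Our second result says that in corank less than $24$, only the lattice keeps changing as $c$ grows.

\begin{theorem}\label{Thm:finite}
\begin{enumerate}[{\rm (1)}]
\item Up to isomorphism, only finitely many VOAs occur as Heisenberg commutants of strongly regular, holomorphic VOAs of corank less than $24$, all central charges taken together.
\item If $V$ is a strongly regular, holomorphic VOA with $0<r(V)<12$, then $r(V)=8$ and its Heisenberg commutant is $V_{\sqrt2E_8}^+$. The VOAs of this kind with central charge $c$ correspond bijectively to the positive-definite even lattices of rank $c-8$ whose discriminant form is the $10$-dimensional quadratic space of plus type over $\mathbb{F}_2$.
\end{enumerate}
\end{theorem}

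Table \ref{T:summary} collects these results.

\begin{table}[ht]
\caption{Holomorphic VOAs of any central charge, by corank}\label{T:summary}
\begin{tabular}{|c|c|c|}
\hline
$r(V)$& Heisenberg commutant& End point $V^t$\\\hline\hline
$0$&$\C\1$& lattice VOA\\\hline
$8$&$V_{\sqrt2E_8}^+$& lattice VOA\\\hline
$1,\dots,7,\ 9,10,11$& does not occur& --\\\hline
$12,\dots,23$& finitely many& lattice VOA\\\hline
$24$& not determined here& lattice VOA or $W\otimes V_L$\\\hline
\end{tabular}
\end{table}

The method also applies to non-holomorphic VOAs. We call two strongly regular VOAs \emph{orbifold equivalent} if they are joined by a finite chain of strongly regular VOAs in which, of any two neighbours, one is a full subVOA of the other. With this definition, the next theorem proves the conjecture of \cite{MR2} for all pointed Witt classes in corank less than $24$, and so in central charge less than $24$.

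\begin{theorem}\label{Thm:Witt}
Let $U$ be a strongly regular VOA with $r(U)<24$, all of whose irreducible modules other than $U$ have positive lowest weight. If $\Rep U$ is Witt equivalent to a pointed category, then $U$ is orbifold equivalent to a lattice VOA. Two such VOAs of the same central charge are orbifold equivalent if and only if their module categories are Witt equivalent.
\end{theorem}

We do not prove the uniqueness of $V^\natural$, and we prove nothing about corank greater than $24$. Theorem \ref{Thm:main} shows that the uniqueness of $V^\natural$ is all that is needed to obtain every holomorphic VOA of corank $24$ from a lattice VOA as well.

\medskip

We now describe the proof of Theorem \ref{Thm:main}. By a theorem of Mason \cite{Ma}, a Cartan subalgebra of $V_1$ lies in a lattice subVOA $V_L$. An isotropic element of $L^*/L$ gives an inner automorphism of $V$. We show that its twisted modules have positive weights, so that the orbifold construction applies. Positivity was obtained in \cite{LS16} when $V_1$ generates a full subVOA, a condition that usually fails for $c>24$. The construction lowers the corank, or keeps it and lowers $\det L$. It therefore stops, and it does so when $L$ is a maximal even lattice.

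It remains to treat maximal $L$. The characters of the Heisenberg commutant see $L$ only through its discriminant form. We may thus replace $L$ by a lattice of signature $(26-r,2)$, where $r=r(V)$, and the central charge disappears from the problem. On this lattice the characters lift to a holomorphic automorphic product of singular weight. If $r<24$, the product does not vanish at some one-dimensional cusp, and its expansion there forces $r=0$. If $r=24$, the product has weight $0$, which forces $L$ to be unimodular.

The use of singular weight to locate a cusp without roots goes back to Borcherds \cite{Bo95}. Automorphic products were attached to the VOAs of central charge $24$ in \cite{SWW,DSW}. Wang and Williams \cite{WW} proved that Borcherds' form $\Phi_{12}$ is the only holomorphic product of singular weight on a maximal lattice, and our argument for $r<24$ is an instance of that idea. We give it in full, together with the weight $0$ case. Exchanging one gluing partner for another is also a known device \cite{Ra}. Schellekens' list is not used. Two recent preprints are used, each once: \cite{Han} for Theorem \ref{Thm:finite} (1), and \cite{OAI} for a corollary on unitarity.

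Section 2 contains background on VOAs and lattices. In Section 3 we study the characters and the lowest weights of the modules of a Heisenberg commutant. Section 4 treats the orbifold construction, and Section 5 treats modular forms of singular weight. Theorems \ref{Thm:main}, \ref{Thm:finite} and \ref{Thm:Witt} are proved in Sections 6, 7 and 8.

\begin{center}
{\bf Notations}

\begin{small}
\begin{tabular}{ll}\\
$C$, $C(\gamma)$& a Heisenberg commutant and its irreducible modules.\\
$\e(x)$& $\exp(2\pi\sqrt{-1}\,x)$.\\
$\II$& the even unimodular lattice of signature $(1,1)$.\\
$\Irr A$& the set of isomorphism classes of irreducible $A$-modules.\\
$L^*$& the dual of a lattice $L$.\\
$r(A)$& the central charge of $A$ minus the rank of $A_1$.\\
$\sigma_h$& the inner automorphism $\exp(-2\pi\sqrt{-1}\,h_{(0)})$.\\
$V^{(h)}$& Li's $\sigma_h$-twisted $V$-module.\\
$x^2$& the norm $\langle x|x\rangle$ of a vector $x$.
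\end{tabular}
\end{small}
\end{center}

\section{Preliminary}
This section collects the results on VOAs and lattices that we use.

\subsection{Vertex operator algebras}
All VOAs are over $\C$. A VOA is \emph{strongly regular} if it is rational, $C_2$-cofinite, self-dual and of CFT-type. It is then simple. It is \emph{holomorphic} if, moreover, it is its only irreducible module. A subVOA is \emph{full} if it has the same conformal vector.

Let $A$ be strongly regular. Then $A_1$ is a reductive Lie algebra, and a Cartan subalgebra $\h$ acts semisimply on every $A$-module \cite{DM,Ma}. We normalize the invariant form by $a_{(1)}b=\langle a|b\rangle\1$ for $a,b\in A_1$. It is non-degenerate on $\h$, and we use it to identify $\h$ with its dual. If $h\in\h$ has rational eigenvalues, then Li's $\Delta$-operator \cite{Li96} defines an irreducible $\sigma_h$-twisted module $A^{(h)}$ on the space $A$. On this module $x\in\h$ and $L(0)$ act as
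\begin{equation}\label{Eq:Li}
x_{(0)}+\langle h|x\rangle\qquad\text{and}\qquad L(0)+h_{(0)}+h^2/2.
\end{equation}

We call a strongly regular VOA $A$ \emph{pointed} if all its irreducible modules are simple currents and all of them except $A$ have positive lowest weight. Positivity is thus part of our definition. Lattice VOAs are pointed, and so are tensor products of pointed VOAs.

\begin{proposition}[{\cite{Ya}, \cite[\S\S3--4]{EMS}}]\label{Prop:sce}
Let $A$ be pointed. Then $\Irr A$ is a finite abelian group under fusion, and the lowest weight modulo $\Z$ is a non-degenerate quadratic form on it. For an isotropic subgroup $H$, the direct sum $A_H$ of the modules in $H$ is a simple VOA extending $A$, unique up to isomorphism. It is pointed, and its irreducible modules are the direct sums over the cosets in $H^\perp/H$.
\end{proposition}

The character group of $H$ acts on $A_H$ with fixed-point subVOA $A$. It fixes each element of $\Irr A_H$, since each irreducible module is graded by a coset of $H$.

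\subsection{Heisenberg commutants}
The \emph{Heisenberg commutant} of a strongly regular VOA $A$ is the commutant $C$ of the subVOA generated by a Cartan subalgebra $\h$ of $A_1$. It has central charge $r(A)$, and $C_1=0$. Cartan subalgebras are conjugate under inner automorphisms, so the isomorphism class of $C$ does not depend on $\h$.

\begin{proposition}[{\cite[Theorem 1]{Ma}, \cite{CKLR,Lin}; see also \cite{MR1}}]\label{Prop:dec}
The VOA $C$ is strongly regular. Its commutant in $A$ is a lattice VOA $V_L$, where $L$ is a positive-definite even lattice of rank $\dim\h$ spanning $\h$. The weights of $A$ for $\h$ form a lattice $\widetilde L$ with $L\subset\widetilde L\subset L^*$, and
\begin{equation}\label{Eq:dec}
A=\bigoplus_{\gamma\in\widetilde L/L}V_{\gamma+L}\otimes C(\gamma),
\end{equation}
where $\gamma\mapsto C(\gamma)$ embeds $\widetilde L/L$ into the group of simple currents of $C$. If $A$ is holomorphic, then $\widetilde L=L^*$ and the $C(\gamma)$ are all the irreducible $C$-modules.
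\end{proposition}

We call $L$ \emph{the lattice of} $A$.

\subsection{Maximal lattices}
The discriminant form of an even lattice $L$ is the group $L^*/L$ with the quadratic form $\gamma^2/2$ modulo $\Z$. The lattice is \emph{maximal} if it has no proper even overlattice, that is, if this form is anisotropic.

\begin{lemma}\label{Lem:lattice}
\begin{enumerate}[{\rm (1)}]
\item A primitive isotropic vector of a maximal even lattice lies in an orthogonal summand isometric to $\II$.
\item Let $L$ be a maximal positive-definite even lattice. Let $r$ be an integer with $0\le r\le24$ and $\rank L+r\in8\Z$. Then there is an even lattice $M$ of signature $(26-r,2)$ which has the discriminant form of $L$ and contains a vector of norm $2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $z$ be such a vector of a lattice $M$, and write $\langle z|M\rangle=d\Z$ with $d>0$. Then $z/d$ is an isotropic vector of $M^*$. By maximality it lies in $M$, so $d=1$. Any $z'\in M$ with $\langle z|z'\rangle=1$ spans with $z$ a copy of $\II$, which splits off.

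(2) By adding copies of $E_8$ and $E_8(-1)$ to $L$, we get a lattice of signature $(24-r+k,k)$ with $k\ge2$. While $k\ge3$, it is indefinite of rank at least $6$. It is then isotropic by Meyer's theorem, and by (1) we can remove a summand $\II$. We arrive at a lattice $M$ with the required signature and discriminant form.

The space $(M\otimes\Q)\oplus\langle-2\rangle$ is indefinite of dimension at least $5$, hence isotropic. So $M\otimes\Q$ contains a vector of norm $2$. Replace $M$ by a maximal even lattice in $M\otimes\Q$ containing this vector. The discriminant form is unchanged, because the maximal lattices in a rational quadratic space form one genus \cite[91:2]{OM}.
\end{proof}

\section{Modules of the Heisenberg commutant}
In this section $V$ is a strongly regular, holomorphic VOA with lattice $L$, Heisenberg commutant $C$ and corank $r$. We put $D=L^*/L$. Our aim is to show that $C$ is pointed.

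\subsection{Characters}
Let $\chi_\gamma(\tau)=\Tr_{C(\gamma)}q^{L(0)-r/24}$, where $q=\e(\tau)$.

\begin{lemma}\label{Lem:char}
For $\gamma\in D$, we have
$$\chi_\gamma(\tau+1)=\e\Big(-\frac{\gamma^2}2-\frac r{24}\Big)\chi_\gamma(\tau),\qquad
\chi_\gamma(-1/\tau)=\frac1{\sqrt{|D|}}\sum_{\delta\in D}\e(\langle\gamma|\delta\rangle)\chi_\delta(\tau).$$
\end{lemma}
\begin{proof}
The first formula holds because $V$ has integral weights. By \eqref{Eq:dec}, for $z\in\h$,
$$Z(\tau,z):=\Tr_V\e(z_{(0)})q^{L(0)-c/24}=\sum_{\gamma\in D}\frac{\theta_{\gamma+L}(\tau,z)}{\eta(\tau)^{\rank L}}\,\chi_\gamma(\tau).$$
Since $V$ is holomorphic, $Z(-1/\tau,z/\tau)=\e(z^2/2\tau)Z(\tau,z)$ by \cite{Mi,KM}. The functions $\theta_{\gamma+L}/\eta^{\rank L}$ transform with the same factor $\e(z^2/2\tau)$ and the matrix $|D|^{-1/2}\e(-\langle\gamma|\delta\rangle)$. They are linearly independent as functions of $z$. Hence the $\chi_\gamma$ transform with the inverse matrix.
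\end{proof}

\subsection{Lowest weights}

\begin{proposition}\label{Prop:pos}
For $\gamma\ne0$, the lowest weight of $C(\gamma)$ is positive. Hence $C$ is pointed, and $\Irr C$ is $D$ with the negative of its quadratic form.
\end{proposition}
\begin{proof}
The $\chi_\delta$ are positive on the imaginary axis. The second formula of Lemma \ref{Lem:char} therefore gives $\chi_\gamma\le\chi_0$ there. Letting $\tau\to\sqrt{-1}\,\infty$, we see that $C(\gamma)$ has no negative weights.

Suppose that $0\ne v\in C(\gamma)$ has weight $0$. Choose $\lambda\in\gamma+L$, and put $a=e^\lambda\otimes v\in V$. This vector has weight $\lambda^2/2$, so $\lambda^2\in2\Z$. We show that $\lambda\in L$; we may assume $\lambda\neq0$.

For $\mu\in L^*$, let $\Omega_\mu=e^\mu\otimes C(\mu)$ be the space of Heisenberg vacuum vectors of weight $\mu$ for $\h$. The sum of the $\Omega_\mu$ is a generalized vertex algebra \cite{DL,Li01} with vertex operators
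$$Y_\Omega(u,z)=\exp\Big(\sum_{n<0}\frac{\mu_{(n)}}nz^{-n}\Big)\,Y(u,z)\,\exp\Big(\sum_{n>0}\frac{\mu_{(n)}}nz^{-n}\Big)\,z^{-\mu_{(0)}}$$
for $u\in\Omega_\mu$. Its grading and its translation operator $\partial$ come from the conformal vector of $C$. Since $\Z\lambda$ is an even lattice, $\Omega=\bigoplus_{k\in\Z}\Omega_{k\lambda}$ is an ordinary vertex algebra. It has no negative weights, and $a$ has weight $0$ in it.

The invariant form of $V$ pairs $a$ non-trivially with some $b\in V_{\lambda^2/2}$ of weight $-\lambda$ for $\h$. As $C(\pm\gamma)$ has no negative weights, $b$ is a vector of weight $0$ in $\Omega_{-\lambda}$, and $L(1)a=0$. By invariance of the form, $a_{(\lambda^2-1)}b$ is a non-zero multiple of $\1$. This vector is the constant term of $Y_\Omega(a,z)b$.

Vectors of weight $0$ in $\Omega$ have commuting vertex operators, because their non-negative products would have negative weight. So $a$ and $b$ generate a commutative associative algebra with derivation $\partial$, and $a$ is invertible in it. Let $m$ be the order of $\gamma$. Then $a^m$ has weight $0$ in $\Omega_{m\lambda}=e^{m\lambda}\otimes C$, so it is a multiple of $e^{m\lambda}\otimes\1$. Hence
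$$0=\partial(a^m)=ma^{m-1}\partial a,$$
and $\partial a=0$. The kernel of $\partial$ in $V$ is the commutant of $C$, which is $V_L$. Thus $\lambda\in L$.
\end{proof}

\begin{corollary}\label{Cor:glue}
The Heisenberg commutant of a pointed VOA $A$ is the Heisenberg commutant of some strongly regular, holomorphic VOA. In particular, it is pointed.
\end{corollary}
\begin{proof}
There is a positive-definite even lattice $N$ whose discriminant form is the negative of $\Irr A$ \cite{Ni}. Extend $A\otimes V_N$ by the graph of an anti-isometry. By Proposition \ref{Prop:sce} this gives a holomorphic VOA $V$, and the commutant of $N\otimes\C$ in $V$ is $A$. So if $\h$ is a Cartan subalgebra of $A_1$, then $\h\oplus(N\otimes\C)$ is one of $V_1$, and the two Heisenberg commutants agree.
\end{proof}

\section{Orbifold construction associated to inner automorphisms}
We keep the notation of Section 3, and show that $V$ can be simplified whenever $L$ is not maximal.

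We use the cyclic orbifold construction in the following form \cite[\S5]{EMS}. Let $g\in\Aut V$ have prime order $p$. Assume that for $0<j<p$ the weights of the irreducible $g^j$-twisted module are positive and lie in $\frac1p\Z$. Then the sum $\widetilde V$ of $V^g$ and the integral weight subspaces of these modules is a strongly regular, holomorphic VOA. Its $\Z_p$-grading defines an automorphism of order $p$, and the orbifold of $\widetilde V$ by this automorphism is $V$.

\begin{proposition}\label{Prop:step}
Assume that $L$ is not maximal. Then the orbifold construction applies to an inner automorphism of $V$ of prime order, and the resulting VOA $\widetilde V$ satisfies one of the following:
\begin{enumerate}[{\rm (1)}]
\item $r(\widetilde V)<r(V)$;
\item $r(\widetilde V)=r(V)$, and the lattice of $\widetilde V$ has smaller determinant than $L$.
\end{enumerate}
\end{proposition}
\begin{proof}
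Choose $h\in L^*$ with $h^2\in2\Z$ whose class generates a subgroup $H\subset D$ of prime order $p$. The automorphism $\sigma_h$ acts on the summand of \eqref{Eq:dec} indexed by $\gamma$ as the scalar $\e(-\langle h|\gamma\rangle)$, so it has order $p$. By \eqref{Eq:Li},
$$V^{(jh)}\cong\bigoplus_{\gamma\in D}V_{jh+\gamma+L}\otimes C(\gamma)$$
as a module for $V_L\otimes C$. The weights of the summand indexed by $\gamma$ lie in $j\langle h|\gamma\rangle+\Z\subset\frac1p\Z$. For $0<j<p$ they are positive: for $\gamma\ne0$ this is Proposition \ref{Prop:pos}, and for $\gamma=0$ it holds because $jh\notin L$. Thus the construction applies and gives
$$\widetilde V=\bigoplus_{\delta\in H}\ \bigoplus_{\gamma\in H^\perp}V_{\delta+\gamma+L}\otimes C(\gamma).$$

The subalgebra $\h$ of $\widetilde V_1$ is toral, so it lies in a Cartan subalgebra. If the inclusion is proper, we are in case (1). Otherwise the Heisenberg commutant of $\widetilde V$ has the same conformal vector as $C$. Its commutant then contains $\bigoplus_{\delta\in H}V_{\delta+L}\otimes\1$. So the lattice of $\widetilde V$ contains $L+\Z h$, and we are in case (2).
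\end{proof}

\section{Modular forms of singular weight}
Here we recall automorphic products, and prove the property of singular weight that we need.

\subsection{Automorphic products}
Let $M$ be a maximal even lattice of signature $(n,2)$ with $n\ge2$. Let $G$ be the identity component of $O(M\otimes\R)$, and let $\Gamma\subset G$ be the group of isometries of $M$ in $G$ acting trivially on $M^*/M$. Write $M\otimes\R$ as the sum of a hyperbolic plane and a space $K_\R$ of signature $(n-1,1)$. If $M$ is isotropic, we do this by a splitting $M=\II\oplus K$. The symmetric space of $G$ is the tube domain
$$\mathcal H=\{Z=X+\sqrt{-1}\,Y\mid X\in K_\R,\ Y\in\mathcal C\},$$
where $\mathcal C$ is one component of $\{Y^2<0\}$. Let $j(g,Z)$ be the usual automorphy factor, so that $({\rm Im}\,gZ)^2=Y^2/|j(g,Z)|^2$.

By a \emph{modular form} of weight $k\in\frac12\Z$ we mean a holomorphic function $\Psi$ on $\mathcal H$ with $\Psi(gZ)=\nu(g)j(g,Z)^k\Psi(Z)$ for $g\in\Gamma$, where $\nu$ is a multiplier system of finite order. If $M$ is isotropic, it has a Fourier expansion
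\begin{equation}\label{Eq:Fourier}
\Psi(Z)=\sum_{\mu\in K\otimes\Q}b(\mu)\,\e(-\langle\mu|Z\rangle).
\end{equation}
Unless $n=2$ and $M$ contains an isotropic plane, the Koecher principle shows that only vectors $\mu$ in the closure of $\mathcal C$ occur.

Suppose that $K=\II\oplus N$, with $N$ positive-definite. We then use coordinates $Z=(\tau,z,w)$ with $z\in N\otimes\C$. The exponentials in \eqref{Eq:Fourier} become $q^a\zeta^\ell s^m$, where $\zeta^\ell=\e(\langle\ell|z\rangle)$, $s=\e(w)$ and $\mu^2=\ell^2-2am$.

\begin{theorem}[{\cite[Theorem 13.3]{Bo98}, \cite{Bo00}, \cite[Proposition 2.6, Theorem 4.2]{Gr}}]\label{Thm:Bor}
Let $F_\gamma=\sum_ma_\gamma(m)q^m$, $\gamma\in M^*/M$, be holomorphic functions on the upper half-plane, with non-negative integral coefficients and finite principal parts. Assume that $F_\gamma(\tau+1)=\e(-\gamma^2/2)F_\gamma(\tau)$ and
$$F_\gamma(-1/\tau)=\frac{(-\sqrt{-1}\,\tau)^{1-n/2}}{\sqrt{|M^*/M|}}\sum_\delta\e(\langle\gamma|\delta\rangle)F_\delta(\tau).$$
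Then there is a non-zero modular form $\Psi$ of weight $a_0(0)/2$ with the following properties.
\begin{enumerate}[{\rm (1)}]
\item If $a_0(-1)>0$, then $\Psi$ vanishes on the divisor $\lambda^\perp$ for every $\lambda\in M$ of norm $2$.
\item Let $n\ge3$ and $M=\II\oplus\II\oplus N$. For $m\in\Z$ and $\ell\in N^*$, put $f(m,\ell)=a_\ell(m-\ell^2/2)$. Then the lowest power of $s$ occurring in $\Psi$ is $s^I$, where
\begin{equation}\label{Eq:I}
\begin{split}
I&=\frac1{2(n-2)}\sum_{\ell}f(0,\ell)\,\ell^2\\
&=\frac1{24}\sum_\ell f(0,\ell)-\sum_{m>0}\Big(\sum_{d\mid m}d\Big)\sum_\ell f(-m,\ell).
\end{split}
\end{equation}
\end{enumerate}
\end{theorem}

\subsection{Fourier coefficients in singular weight}
The next lemma is well known when $M$ contains an isotropic plane (cf.\ \cite{Bo95}). We also need it when there is none.

\begin{lemma}\label{Lem:sing}
Let $\Psi$ be a modular form of weight $k=(n-2)/2$.
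\begin{enumerate}[{\rm (1)}]
\item If $M$ contains no isotropic plane, then $\Psi$ is constant.
\item If $n\ge3$ and $K$ is isotropic, then $b(\mu)=0$ unless $\mu^2=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(2) Write $K=\II\oplus N$ by Lemma \ref{Lem:lattice}. For $m>0$, the coefficient of $s^m$ in $\Psi$ is a holomorphic Jacobi form of weight $(\rank N)/2$. The coefficients of its theta decomposition are holomorphic modular forms of weight $0$ for a subgroup of finite index in $SL(2,\Z)$. They are therefore constant, so only terms with $\mu^2=0$ occur. For $m=0$ we have $\mu^2=\ell^2\ge0$, while $\mu^2\le0$ by the Koecher principle.

(1) The function $|\Psi(Z)|^2|Y^2|^k$ is $\Gamma$-invariant. We claim that it is integrable on $\Gamma\backslash\mathcal H$. If $M$ is anisotropic, this quotient is compact. Otherwise, by reduction theory, it is covered by a compact set and finitely many cusp neighbourhoods. In each of these, $Y=tY_0$ with $t\ge1$, and $X$ and $Y_0$ range over compact sets. There $\Psi$ is bounded by the Koecher principle, and the invariant measure $|Y^2|^{-n}dX\,dY$ contributes $t^{-n-1}dt$. The claim follows since $t^{2k-n-1}=t^{-3}$.

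For $g\in G$, put $\Psi_g(Z)=j(g,Z)^{-k}\Psi(gZ)$. This function of $Z$ is determined by the coset $\Gamma g$ up to a constant of absolute value $1$. We choose these constants measurably in $g$. Since $G$ is transitive on $\mathcal H$, the claim gives
$$\int_{\Gamma\backslash G}|\Psi_g(Z)|^2dg=\kappa\,|Y^2|^{-k}$$
with a finite constant $\kappa$. So $Z\mapsto(\Psi_g(Z))_g$ is a locally bounded, hence holomorphic, map from $\mathcal H$ to $L^2(\Gamma\backslash G)$. It follows that
\begin{equation}\label{Eq:kernel}
\int_{\Gamma\backslash G}\Psi_g(Z)\overline{\Psi_g(Z')}\,dg=4^k\kappa\,\big((Z-\overline{Z'})^2\big)^{-k},
\end{equation}
because both sides are holomorphic in $(Z,\overline{Z'})$ and agree for $Z=Z'$.

Let $P$ be a holomorphic differential operator with constant coefficients which annihilates $(Z^2)^{-k}$. Apply $P$ in $Z$ and its conjugate in $Z'$ to \eqref{Eq:kernel}, and put $Z'=Z$. We get $\int|P\Psi_g(Z)|^2dg=0$. The integrand is continuous in $g$, so $P\Psi=0$.

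If $k=0$, we may take for $P$ any first derivative, and $\Psi$ is constant. If $k>0$, then $M$ has rank at least $5$, so $M=\II\oplus K$ with $K$ anisotropic. The Laplacian $\square$ of $K\otimes\C$ satisfies
$$\square\,(Z^2)^{-k}=2k(2k+2-n)(Z^2)^{-k-1}=0.$$
Hence $\square\Psi=0$, that is, $\mu^2b(\mu)=0$ for all $\mu\in K\otimes\Q$. As $K$ is anisotropic, only $\mu=0$ occurs in \eqref{Eq:Fourier}.
\end{proof}

\section{Holomorphic VOAs of corank at most $24$}
We now determine the VOAs of corank at most $24$ to which Proposition \ref{Prop:step} does not apply, and deduce the main theorem.

\subsection{The case of a maximal lattice}

\begin{theorem}\label{Thm:gap}
Let $V$ be a strongly regular, holomorphic VOA whose lattice $L$ is maximal. If $r(V)\le24$, then either $r(V)=0$, or $r(V)=24$ and $L$ is unimodular.
\end{theorem}
\begin{proof}
Put $r=r(V)$ and $n=26-r$. The central charge $\rank L+r$ is a multiple of $8$, so Lemma \ref{Lem:lattice} (2) provides a maximal lattice $M$ of signature $(n,2)$ with $M^*/M\cong L^*/L$. Set
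$$F_\gamma=\chi_\gamma/\eta^{24-r}.$$
Since $r\le24$, these functions have non-negative integral coefficients. By Lemma \ref{Lem:char} and the equality $(r-24)/2=1-n/2$, they satisfy the hypotheses of Theorem \ref{Thm:Bor}. From $C_0=\C\1$ and $C_1=0$ we get
$$F_0=q^{-1}+(24-r)+O(q).$$
We obtain a non-zero modular form $\Psi$ of weight $(24-r)/2=(n-2)/2$. It has a zero, because $M$ contains a vector of norm $2$. So $\Psi$ is not constant, and by Lemma \ref{Lem:sing} (1) the lattice $M$ contains an isotropic plane. By Lemma \ref{Lem:lattice} (1), $M=\II\oplus K$ with $K$ isotropic.

If $r=24$, then $K$ has rank $2$, so $K\cong\II$. Thus $M$, and hence $L$, is unimodular.

Let $r<24$. Since $\Psi$ is not constant, $b(\mu_0)\ne0$ for some $\mu_0\ne0$. By Lemma \ref{Lem:sing} (2), $\mu_0$ is isotropic. As $K$ is maximal, Lemma \ref{Lem:lattice} (1) gives a splitting $K=\II\oplus N$ with $\mu_0\in\II\otimes\Q$. We choose the coordinates for this splitting so that the exponential attached to $\mu_0$ is a power of $q$. Then $s^0$ occurs in $\Psi$, so $I\le0$ in Theorem \ref{Thm:Bor} (2).

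All $f(m,\ell)$ are non-negative. The first expression in \eqref{Eq:I} therefore shows that $I=0$ and that $f(0,\ell)=0$ for $\ell\ne0$. The second one now gives
$$0=I\le\frac{f(0,0)}{24}-f(-1,0)=\frac{24-r}{24}-1=-\frac r{24}.$$
Hence $r=0$.
\end{proof}

We shall also use the theorem in the following form.

\begin{corollary}\label{Cor:gap}
Let $C$ be a pointed VOA with $C_1=0$. Its central charge $r$ is a non-negative integer, and $C=\C\1$ if $r=0$. If $0<r<24$, then $\Irr C$ has a non-zero isotropic element.
\end{corollary}
\begin{proof}
By Corollary \ref{Cor:glue}, $C$ is the Heisenberg commutant of a holomorphic VOA of corank $r$. The first two assertions follow from \cite{DM}. The last one follows from Theorem \ref{Thm:gap} and Proposition \ref{Prop:pos}.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:main}}
Starting from $V^0=V$, apply Proposition \ref{Prop:step} as long as the lattice is not maximal. At each step the pair (corank, determinant of the lattice) decreases lexicographically. Both entries are non-negative integers, so we reach a VOA $V^t$ with maximal lattice $L$ and $r(V^t)\le r(V)\le24$.

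By Theorem \ref{Thm:gap} there are two cases. If $r(V^t)=0$, then $V^t$ is a lattice VOA by \cite{DM}. Otherwise $r(V^t)=r(V)=24$ and $L$ is unimodular. By Proposition \ref{Prop:dec}, $V^t$ is then the tensor product of $V_L$ and its Heisenberg commutant $W$, and $W$ is holomorphic with $W_1=0$.

Finally, each step can be reversed by a cyclic orbifold construction, as recalled in Section 4.\qed

\begin{remark}\label{Rem:sharp}
An inner automorphism of $V^\natural\otimes V_L$ acts only on the second factor. If it has finite order, it is conjugate to some $\sigma_h$ with $h\in L\otimes\Q$. Any resulting orbifold is again of the form $V^\natural\otimes V_{L'}$. So no sequence of orbifolds by inner automorphisms leads from $V^\natural\otimes V_L$ to a lattice VOA.
\end{remark}

\section{The list of Heisenberg commutants}
This section contains the proof of Theorem \ref{Thm:finite}. Let $\mathcal P_r$ be the set of isomorphism classes of pointed VOAs $C$ of central charge $r$ with $C_1=0$. By Section 3, these are exactly the Heisenberg commutants of holomorphic VOAs of corank $r$.

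\subsection{A recursion}
Call $C\in\mathcal P_r$ \emph{saturated} if $(C_H)_1\ne0$ for every non-zero isotropic subgroup $H$ of $\Irr C$. Given any $C\in\mathcal P_r$, choose $H$ maximal with $(C_H)_1=0$. Then $C_H$ is saturated. Hence
\begin{equation}\label{Eq:sat}
C=(C^\sharp)^B,
\end{equation}
where $C^\sharp\in\mathcal P_r$ is saturated and $B\subset\Aut C^\sharp$ is a finite abelian group acting trivially on $\Irr C^\sharp$.

\begin{lemma}\label{Lem:rec}
Let $0<r<24$, and let $C\in\mathcal P_r$ be saturated. Then $C=E^g$ for a pointed VOA $E$ and an automorphism $g$ of prime order $p$ with the following properties. Let $N$ be the lattice of $E$, let $m$ be its rank, and let $\widetilde N$ be the lattice of weights of $E$.
\begin{enumerate}[{\rm (1)}]
\item $E_1$ is non-zero and abelian. In particular $N$ has minimal norm at least $4$, and the Heisenberg commutant $C'$ of $E$ lies in $\mathcal P_{r-m}$ with $m>0$.
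\item $g$ acts on $N$ without non-zero fixed vectors, and $(1-g)\widetilde N^*\subset N$.
\item $\det N\cdot\det\widetilde N\le p^{2m/(p-1)}\le4^m$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Corollary \ref{Cor:gap}, $\Irr C$ has an isotropic subgroup $H$ of prime order $p$. Let $E=C_H$, and let $g$ generate the character group of $H$. Then $E_1\ne0$ because $C$ is saturated, and $g$ fixes no non-zero vector of $E_1$ because $C_1=0$. An automorphism of finite order of a non-zero semisimple Lie algebra has non-zero fixed vectors. So the reductive Lie algebra $E_1$ is abelian. With Corollary \ref{Cor:glue}, this proves (1).

It follows that $g$ preserves $N$ and $\widetilde N$. For $x\in\widetilde N^*$ we have $\sigma_x=1$, so
$$E^{(x)}\cong\bigoplus_{\gamma\in\widetilde N/N}V_{x+\gamma+N}\otimes C'(\gamma)$$
is an irreducible untwisted $E$-module. The $C'(\gamma)$ are pairwise non-isomorphic, so its isomorphism class determines $x+N$. Now $E^{(x)}$ and $E^{(gx)}$ are conjugate under $g$, and $g$ acts trivially on $\Irr E$. Hence $x-gx\in N$, which proves (2).

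The characteristic polynomial of $g$ on $N$ is a power of the $p$-th cyclotomic polynomial, so $\det(1-g)=p^{m/(p-1)}$. Comparing determinants in the inclusion in (2) gives (3).
\end{proof}

\subsection{Proof of Theorem \ref{Thm:finite} (1)}
We use two facts about a strongly regular VOA $A$. The group $\Aut A$ is linear algebraic \cite{DG}, and every derivation of $A$ has the form $a_{(0)}$ with $a\in A_1$ \cite{Han}. In particular, $\Aut A$ is finite when $A_1=0$.

We show by induction on $r<24$ that $\mathcal P_r$ is finite. For $r=0$ this is part of Corollary \ref{Cor:gap}. Let $r>0$. By \eqref{Eq:sat} and the finiteness of $\Aut C^\sharp$, it suffices to consider saturated $C$.

Take $E$ and $g$ as in Lemma \ref{Lem:rec}. By induction there are finitely many possibilities for $C'$. The group $\widetilde N/N$ embeds in $\Irr C'$, so Lemma \ref{Lem:rec} (3) gives
$$\det N\le2^m\,|\widetilde N/N|\le2^m\,|\Irr C'|.$$
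Thus $N$ has bounded rank and determinant, which leaves finitely many lattices. By Proposition \ref{Prop:sce}, $V_N\otimes C'$ has finitely many simple current extensions $E$. The prime $p$ is bounded because $p-1$ divides $m$. A complex linear algebraic group has finitely many conjugacy classes of elements of a given finite order. Hence there are finitely many possibilities for $C=E^g$.\qed

\subsection{Identification in corank less than $12$}
Let $\gamma_m$ be Hermite's constant. A positive-definite lattice of rank $m$ and minimal norm at least $\mu$ has determinant at least $(\mu/\gamma_m)^m$. We use the following facts from \cite[Chapters 1, 4 and 16]{CS}: $\gamma_m^2<2$ for $m\le3$; $\gamma_m<2.28$ for $m\le10$; $E_8$ has covering radius $1$; and the only non-zero unimodular lattices of rank at most $12$ without vectors of norm $1$ are $E_8$ and $D_{12}^+$.

\begin{lemma}\label{Lem:E8}
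Let $N$ be a positive-definite even lattice of rank $m$ with $0<m<12$ and of minimal norm at least $4$. Let $g$ be an isometry of prime order $p$ without non-zero fixed vectors, such that $(1-g)N^*\subset N$. Then $p=2$ and $N\cong\sqrt2E_8$.
\end{lemma}
\begin{proof}
We have $\det N\le p^{m/(p-1)}$. If $p$ were odd, then $m$ would be even and $\gamma_m\ge4/\sqrt3>2.3$, which is impossible. So $g=-1$ and $2N^*\subset N$.

The lattice $P=\sqrt2N^*$ is integral. Its dual $P^*=N/\sqrt2$ has minimal norm at least $2$, and $2P^*\subset P$. Let $Q$ be a maximal integral overlattice of $P$, so that $Q\subset Q^*\subset P^*$. The norm defines a homomorphism $Q^*\to\frac12\Z/\Z$, and by maximality its kernel is $Q$. Hence $\det Q\le2$.

Suppose that $\det Q=2$. Glue $Q$ to $\Z\alpha$, where $\alpha^2=2$, to get a unimodular lattice of rank at most $12$. A vector of this lattice with both components non-zero has norm at least $5/2$. So it has no vectors of norm $1$, and $\{\pm\alpha\}$ is an irreducible component of its root system. Neither $E_8$ nor $D_{12}^+$ has such a component.

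Therefore $Q\cong E_8$. Every coset of $Q$ in $P^*$ contains a vector of norm at most $1$, so $P^*=Q$ and $N\cong\sqrt2E_8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:finite} (2)]
Put $T=V_{\sqrt2E_8}^+$. By \cite{Sh}, $\Irr T$ is the $10$-dimensional quadratic space of plus type over $\mathbb F_2$, its non-zero elements have lowest weight $1/2$ or $1$, and $\Aut T$ maps isomorphically onto its orthogonal group.

We prove by induction on $r$ that $C\cong T$ for every $C\in\mathcal P_r$ with $0<r<12$. Since $\Aut T$ acts faithfully on $\Irr T$, we may assume by \eqref{Eq:sat} that $C$ is saturated. Apply Lemma \ref{Lem:rec}. By induction, $C'$ is $T$ or $\C\1$.

Suppose that $C'\cong T$, so that $m\le3$. The weights of $T$-modules lie in $\frac12\Z$, so every $x\in\widetilde N$ has integral norm. If $x^2=1$, then $C'(x)$ has lowest weight $1/2$, and $E_1$ contains a vector of non-zero weight $x$ for the Cartan subalgebra. This is impossible, as $E_1$ is abelian. So $\widetilde N$ has minimal norm at least $2$, and
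$$\det N\cdot\det\widetilde N\ge(8/\gamma_m^2)^m>4^m.$$
This contradicts Lemma \ref{Lem:rec} (3).

Hence $C'=\C\1$, $E=V_N$ and $\widetilde N=N$. By Lemma \ref{Lem:E8}, $N\cong\sqrt2E_8$ and $g$ is a lift of $-1$. All such lifts are conjugate by inner automorphisms, so $C\cong T$.

A holomorphic VOA with Heisenberg commutant $T$ is determined by its lattice $L$ and an anti-isometry $L^*/L\to\Irr T$, and every such pair occurs (Propositions \ref{Prop:sce} and \ref{Prop:dec}). All these anti-isometries are conjugate under $\Aut T$. Since $L$ is an invariant of the VOA, we obtain the stated bijection.
\end{proof}

\section{Orbifold equivalence and unitarity}
We close with two applications.

\subsection{Proof of Theorem \ref{Thm:Witt}}
First let $A$ be pointed with $r(A)<24$. We show by induction on $r(A)$ that $A$ is orbifold equivalent to a lattice VOA. By Proposition \ref{Prop:dec}, $A$ has a full subVOA $V_L\otimes C$ with $C\in\mathcal P_{r(A)}$. If $r(A)=0$, this is $V_L$. Otherwise, \eqref{Eq:sat} and Lemma \ref{Lem:rec} show that $C$ is a full subVOA of a pointed VOA $E$ with $E_1\ne0$. Then $V_L\otimes E$ is pointed, has smaller corank, and is orbifold equivalent to $A$.

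Now let $U$ be as in the theorem. We use the standard correspondence between extensions of $U$ and algebras in $\Rep U$ (see \cite{HKL,MR2}). Under our positivity assumption, a connected \'etale algebra in $\Rep U$ is a strongly regular VOA $A$ containing $U$ as a full subVOA. The category $\Rep A$ consists of its local modules and is Witt equivalent to $\Rep U$. Take $A$ maximal. Then $\Rep A$ is the unique completely anisotropic category in its Witt class, and so it is pointed \cite[\S5]{DMNO}. By Frobenius reciprocity, an irreducible $A$-module other than $A$ contains no copy of $U$, so it has positive lowest weight. Thus $A$ is pointed, and $r(A)\le r(U)$. This proves the first assertion.

Orbifold equivalence preserves the central charge and the Witt class. For the second assertion it therefore suffices to consider lattice VOAs $V_L$ and $V_{L'}$ of the same rank $c$ with Witt equivalent module categories. Their discriminant forms are then Witt equivalent \cite[\S5.3]{DMNO}. So $L\oplus L'(-1)$ has an even unimodular overlattice of signature $(c,c)$, which is a sum of copies of $\II$. By Witt's cancellation theorem, $L\otimes\Q\cong L'\otimes\Q$. After identifying these spaces, $V_{L\cap L'}$ is a full subVOA of both $V_L$ and $V_{L'}$.\qed

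\subsection{Unitarity}
Carpi and Codogni \cite[Conjecture 14.1]{CC} conjecture that every holomorphic VOA is unitary. This is known for $c=24$ and $V_1\ne0$ \cite{La23,CGGH}. The following corollary relies on the preprint \cite{OAI}, by which every unitary, strongly regular VOA is completely unitary, and on the theorem of \cite{CGGH} that every simple extension of CFT-type of a completely unitary VOA is unitary.

\begin{corollary}
Every strongly regular, holomorphic VOA of corank less than $24$ is unitary.
\end{corollary}
\begin{proof}
Lattice VOAs are unitary. By Theorem \ref{Thm:main}, it suffices to show that if a holomorphic VOA $V$ is unitary, then so is its orbifold by an automorphism $g$ of prime order.

The algebraic group $\Aut V$ acts faithfully on a finite sum of weight spaces. It is closed under adjoints, since the adjoint of $f$ is $\theta f^{-1}\theta$, where $\theta$ is the anti-linear involution of $V$. Its unitary elements thus form a maximal compact subgroup, and after conjugation we may assume that $g$ is unitary. Then $V^g$ is unitary. It is strongly regular (see \cite{EMS}), hence completely unitary. The orbifold is a simple extension of $V^g$ of CFT-type, so it is unitary.
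\end{proof}

\end{document}
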